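\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\CN}{\mathcal N}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\tv}{\tilde v}
\newcommand{\tu}{\tilde u}
\newcommand{\bv}{\bar v}
\newcommand{\bu}{\bar u}
\newcommand{\bp}{\bar\phi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Ion-acoustic shocks of arbitrary amplitude]{Ion-acoustic shocks of arbitrary amplitude in a collisional plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

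\begin{abstract}
We study shock waves of the one-dimensional Navier--Stokes--Poisson system for ions, with no restriction on their strength. We first prove that every Lax shock has exactly one travelling wave profile, for all values of the temperature, viscosity and Debye length. We then show that the profile is monotone below an explicit Debye length, which is sharp in a range containing all ion temperatures $T\le2$. Finally, we prove that every monotone profile is asymptotically orbitally stable, without a zero mass condition. The stability theorem includes cold ions, $T=0$, and extends to the oscillatory profiles just beyond the threshold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The structure of an ion-acoustic shock is set by two competing effects. Viscosity favours a monotone transition, while charge separation disperses the wave and can leave oscillations behind the front. The mathematical study of these shocks was begun by Duan, Liu and Zhang \cite{DLZ}. To our knowledge, all existence and stability theorems obtained since then require the shock to be weak, and the stability theorems also require a positive ion temperature. In this paper we remove both restrictions.

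\subsection{Equations of motion}

In Lagrangian coordinates, viscous ions in a background of Boltzmann electrons obey
\begin{equation}\label{NSP}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+(T/v)_x=\mu(u_x/v)_x-\phi_x/v,\\
&-\la^2(\phi_x/v)_x=1-ve^{\phi},
\end{aligned}\right.\qquad t>0,\ x\in\R.
\end{equation}
The unknowns are the specific volume $v>0$, the velocity $u$ and the potential $\phi$. The constants are the temperature $T\ge0$, the viscosity $\mu>0$ and the Debye length $\la>0$. We prescribe
\begin{equation}\label{data}
[v,u](0,x)=[v_0,u_0](x),\qquad
\lim_{x\to\pm\infty}[v,u,\phi]=[v_\pm,u_\pm,\phi_\pm],\quad \phi_\pm=-\log v_\pm .
\end{equation}
Put $E=\phi_x/v$ and $Z=e^\phi-\la^2E^2/2$. The Poisson equation becomes
\begin{equation}\label{ZE}
Z_x=E,\qquad \la^2E_x=v\big(Z+\la^2E^2/2\big)-1 .
\end{equation}
As observed in \cite{DLZ}, the momentum equation is then a conservation law:
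\[
u_t+p_x=\mu(u_x/v)_x,\qquad p=T/v+Z.
\]

\subsection{Existence of shock profile}

By the symmetry $[x,u]\mapsto[-x,-u]$ it suffices to treat 2-shocks. The Lax and Rankine--Hugoniot conditions, assumed throughout, are
\begin{equation}\label{RH}
0<v_-<v_+,\qquad s=\sqrt{\frac{T+1}{v_-v_+}},\qquad u_+-u_-=-s(v_+-v_-).
\end{equation}
A \emph{shock profile} is a smooth solution $[\bv,\bu,\bp](x-st)$ of \eqref{NSP} with $\bv>0$ and with the limits in \eqref{data}. It is \emph{monotone} if $\bv'>0$ and $\bp'<0$ on $\R$. Define
\begin{equation}\label{lastar}
b=(T+1)\frac{v_-}{v_+}-T<1,\qquad
\la_*=\mu s v_-^{3/2}\max_{0<\ka\le1/\sqrt2}\frac{\ka(1-\ka^2)}{1-b(1-\ka^2)} .
\end{equation}

\begin{theorem}\label{thm1}
Let $T\ge0$ and $\mu,\la>0$, and let the end states satisfy \eqref{RH}.
\begin{enumerate}
\item[(i)] A shock profile exists, and any two profiles differ by a translation. The profile approaches its end states exponentially, together with its derivatives.
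\item[(ii)] If $\la\le\la_*$, the profile is monotone.
\item[(iii)] Suppose $b\ge-2$, which always holds if $T\le2$. If $\la>\la_*$, the profile is not monotone. If moreover $b\ge0$ or $\la$ is sufficiently close to $\la_*$, then $\bv'$ and $\bp'$ change sign infinitely often near $-\infty$.
\end{enumerate}
\end{theorem}

For $v_+-v_-$ small, a monotone profile was constructed in \cite{DLZ} by a center manifold reduction. Weak profiles for heat-conducting ions were obtained in the same way by Duan and Li \cite{DL} and by Li and Yuan \cite{LY}. Since $\la_*\to\infty$ as $v_+\to v_-$, the profiles of \cite{DLZ} fall under part (ii) once they are weak enough. The construction of oscillatory profiles was posed as a question in \cite{DLZ}, and parts (i) and (iii) answer it.

The model for this dichotomy is the theorem of Bona and Schonbek \cite{BS} on the KdV--Burgers equation. Indeed, take the scaling of \cite{DLZ}: $\mu=\vep\bar\mu$, $\la=\vep^{1/2}\bar\la$, $v_-=1$ and $s^2v_+^2=T+1$ to leading order, with Eulerian shock speed $\sqrt{T+1}-\vep$. Then $\la\le\la_*$ reads $\bar\la^2/\bar\mu^2\le\sqrt{T+1}/8+o(1)$, which is the KdV--Burgers threshold.

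\subsection{Dynamical stability of shock profile}

Set
\[
j=1\quad\text{if }T>0,\qquad j=2\quad\text{if }T=0 .
\]
We consider solutions whose difference from $[\bv,\bu,\bp](x-st)$ is continuous in time with values in $H^j\times H^1\times H^2$, the velocity component being also in $L^2_{\rm loc}([0,\infty);H^2)$. Given a shift $X(t)$, write
\[
y=x-st-X(t),\qquad [\tv,\tu,\tilde\phi](t,x)=[v,u,\phi](t,x)-[\bv,\bu,\bp](y).
\]

\begin{theorem}\label{thm2}
Fix $T\ge0$, $\mu>0$ and end states satisfying \eqref{RH}, of any strength. Let $\la_0$ be a Debye length whose profile is monotone, for instance any $\la_0\in(0,\la_*]$. There are positive constants $\delta_0,\vep_0,\theta,C$ with the following properties.

{\rm(i)} Let $|\la-\la_0|\le\delta_0$, let $[\bv,\bu,\bp]$ be the profile for $\la$, and suppose
\[
\vep:=\|v_0-\bv\|_{H^j}+\|u_0-\bu\|_{H^1}\le\vep_0 .
\]
Then \eqref{NSP}--\eqref{data} has a unique global solution, and there is $X\in C^1([0,\infty))$ with $|X(0)|\le C\vep$ such that
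\begin{multline}\label{mainest}
\sup_{t\ge0}\big(\|\tv\|_{H^j}^2+\|\tu\|_{H^1}^2+\|\tilde\phi\|_{H^2}^2\big)\\
+\int_0^\infty\Big(\|[\tv_x,\tu_x,\tu_{xx},\tilde\phi_x]\|_{L^2}^2+\|e^{-\theta|y|}[\tv,\tu]\|_{L^2}^2+\dot X^2\Big)dt\le C\vep^2 .
\end{multline}
Moreover,
\begin{equation}\label{LT}
\|[\tv,\tu,\tilde\phi](t)\|_{L^\infty}+|\dot X(t)|\to0\qquad(t\to\infty).
\end{equation}

{\rm(ii)} Suppose in addition that $\la=\la_0$ and $[v_0-\bv,u_0-\bu]=[\Phi_0',\Psi_0']$ with $\|[\Phi_0,\Psi_0]\|_{L^2}\le\vep_0$. Then $X(t)\to0$, so the solution converges uniformly to the unshifted profile.
\end{theorem}

Thus every shock is stable for all $\la$ in an interval $(0,\la^\sharp)$ with $\la^\sharp>\la_*$. When $b\ge-2$, this interval contains oscillatory profiles.

\begin{remark}
The constant $\vep_0$ depends on the profile. In contrast with the statements in \cite{DLZ,KKS}, we do not claim that it is uniform as $v_+\to v_-$. The stability of strongly oscillatory profiles is not decided here, and no decay rate is obtained.
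\end{remark}

For weak shocks and $T>0$, stability under zero mass perturbations was proved in \cite{DLZ}, where the case $T=0$ was left open. Periodic perturbations were treated in \cite{LMY}. Kang, Kwon and Shim \cite{KKS} removed the zero mass condition for $H^2$ perturbations by the method of $a$-contraction with shifts; theirs is the closest earlier result. Shim proved the stability of composite waves \cite{S1}, as well as spectral stability and transversality of the profile \cite{S2}. The heat-conducting case is studied in \cite{DL,LY}. All these works assume small amplitude and positive temperature.

For the Navier--Stokes equations, the energy method for anti-derivatives goes back to Matsumura and Nishihara \cite{MN} and Goodman \cite{G}. Vasseur and Yao \cite{VY} and He and Huang \cite{HH} combined it with the effective velocity of Shelukhin and Bresch--Desjardins \cite{BD} to treat large shocks under zero mass perturbations. Mascia and Zumbrun \cite{MZ} treated large shocks by Green's function estimates, given spectral stability. For KdV--Burgers shocks we refer to Pego \cite{P} in the monotone case and to \cite{BBHY,CEKS} in the oscillatory case.

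\subsection{Idea of the proof of main results}

In the variables $[\log v,Z,E]$, the profile equations form a competitive system in the sense of Hirsch \cite{Hi}. Hence two profiles can never be ordered, which gives uniqueness and transversality. Existence and monotonicity follow from Wa\.zewski's principle. For monotonicity we use an exponential barrier of the kind familiar from Fisher--KPP fronts.

The stability proof has three ingredients. First, the linearization of $v\mapsto p$ is $-M$, where $M=T/v^2+B^{-1}$ and $B$ is a positive Sturm--Liouville operator. Along a monotone profile, $M^{-1}$ increases in the sense of quadratic forms. It can therefore replace the scalar weight of \cite{MN,VY,HH}, also when $T=0$.

Second, we apply this weighted estimate to the \emph{fluxes} of the conservation laws in the frame of the shock, instead of the anti-derivatives. The fluxes solve the linearized integrated system, and they are square integrable whatever the mass of the perturbation. They vanish on every translate of the profile, and by transversality they measure the distance to these translates.

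Third, the remaining cubic terms are not controlled by the dissipation, but they are time derivatives up to controlled errors.

\subsection{Organization and notations}

Theorem \ref{thm1} is proved in Section \ref{sec2} and Theorem \ref{thm2} in Section \ref{sec3}. The Appendix treats the Poisson equation and the cubic terms.

\medskip\noindent{\it Notations.}
The norm and inner product of $L^2(\R)$ are $\|\cdot\|$ and $\ip\cdot\cdot$; the latter also denotes the $H^{-1}$--$H^1$ pairing. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ if also $g\lesssim f$. The positive constants $C$ and $c$ may change from line to line.

\section{Existence for shock profiles of arbitrary amplitude}\label{sec2}

\subsection{Reformulation}

In this section we drop the bars and put $w=\log v$. Along a profile, $u=u_--s(v-v_-)$ and $E'\to0$ at $\pm\infty$. Since $\phi'=vE$ and $\phi$ converges, also $E\to0$. Integrating the momentum equation, we find that $U=[w,Z,E]$ solves
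\begin{equation}\label{ODE}
\left\{\begin{aligned}
\mu s\,w'&=K-s^2v-T/v-Z,\qquad K=s^2(v_-+v_+),\\
Z'&=E,\\
\la^2E'&=v(Z+\la^2E^2/2)-1 .
\end{aligned}\right.
\end{equation}
We abbreviate this as $U'=f(U)$. The set $\Omega=\{Z+\la^2E^2/2>0\}$ is invariant, and on it $\phi:=\log(Z+\la^2E^2/2)$ satisfies $\phi'=vE$. The only equilibria are $U_\pm=[\log v_\pm,1/v_\pm,0]$. Thus profiles correspond exactly to orbits in $\Omega$ from $U_-$ to $U_+$. Along any orbit in $\Omega$,
\begin{equation}\label{Lyap}
H:=Kv-\tfrac12s^2v^2-T\log v-vZ+\phi\quad\text{satisfies}\quad H'=\mu s\,v\,(w')^2 .
\end{equation}

The Jacobian matrix is
\begin{equation}\label{Jac}
f'(U)=\begin{pmatrix}(T/v-s^2v)/(\mu s)&-1/(\mu s)&0\\0&0&1\\ ve^\phi/\la^2&v/\la^2&vE\end{pmatrix}.
\end{equation}
The eigenvalues of $J_\pm=f'(U_\pm)$ are the roots of
\[
P_\pm(k)=1+(\mu sk+s^2v_\pm-T/v_\pm)(\la^2k^2-v_\pm),
\]
with eigenvectors $e_\pm(k)=[\la^2k^2-v_\pm,\,1,\,k]$. We have $P_+(0)<0<P_-(0)$, and $P_\pm(k)=1$ when $\la^2k^2=v_\pm$. So $J_+$ has real eigenvalues
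\[
k_1<-\sqrt{v_+}/\la<k_2<0<k_3,
\]
and $J_-$ has an eigenvalue $k_1^-<-\sqrt{v_-}/\la$. The product of the three roots of $P_-$ is negative, and so is the sum $-v_-/\la^2$ of their pairwise products. Hence the other two roots have positive real parts. Both equilibria are hyperbolic, and every profile converges to them exponentially.

We use the following fact on asymptotic integration \cite[Chapter X]{Ha}. If $A(y)$ tends exponentially to $A_0$ at one end of $\R$, then at that end every nonzero solution of $Y'=AY$ has the form
\begin{equation}\label{asy}
Y=Y_0+o(|Y_0|),\qquad Y_0'=A_0Y_0,\quad Y_0\ne0 .
\end{equation}

\subsection{Uniqueness}

Let $\CK=\{Y\in\R^3:Y_1\ge0,\ Y_2\ge0,\ Y_3\le0\}$. The eigenvectors $e_+(k_1)$ and $e_-(k_1^-)$ lie in the interior of $\CK$.

\begin{lemma}\label{cone}
Let $A(y)$ be continuous, tend exponentially to $J_\pm$ as $y\to\pm\infty$, and have off-diagonal entries of the same signs as in \eqref{Jac}. If $Y\not\equiv0$ is a bounded solution of $Y'=AY$ on $\R$, then $Y(y)\notin\CK\cup(-\CK)$ for all $y$, and
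\[
\lim_{y\to+\infty}e^{-k_2y}Y(y)=c_Y\,e_+(k_2)\quad\text{with }c_Y\ne0 .
\]
In particular, the bounded solutions form a space of dimension at most one.
\end{lemma}

\begin{proof}
In the coordinates $[Y_1,Y_2,-Y_3]$, the matrices $-A(y)$ and $-J_-$ are irreducible and have nonnegative off-diagonal entries. So if $Y(y_0)\in\CK$, then $Y(y)\in\CK\setminus\{0\}$ for all $y\le y_0$. By the Perron--Frobenius theorem, $J_-$ has a left eigenvector $\ell$ for $k_1^-$ with $\ell\cdot Y\ge c|Y|$ on $\CK$. Then
\[
(\ell\cdot Y)'=(k_1^-+o(1))\,\ell\cdot Y\qquad(y\to-\infty),
\]
and $Y$ is unbounded, a contradiction. The same applies to $-Y$.

At $+\infty$, the function $Y_0$ in \eqref{asy} is a combination of $e^{k_1y}e_+(k_1)$ and $e^{k_2y}e_+(k_2)$. If the second coefficient vanished, $Y$ would lie in $\pm\CK$ for large $y$. Thus $c_Y\ne0$, and the linear map $Y\mapsto c_Y$ is injective.
\end{proof}

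\begin{proposition}\label{uniq}
Any two profiles differ by a translation.
\end{proposition}

\begin{proof}
Let $U$ be a profile and apply Lemma \ref{cone} to $U'$. We claim that $c_{U'}<0$. Otherwise $Z<Z_+$ near $+\infty$. Since $Z_->Z_+$, the function $Z$ then attains a minimum below $Z_+$. At that point $E=0$ and $E'\ge0$, so $Z\ge1/v$. Since $U'=[w',0,E']\notin-\CK$, we also have $w'>0$. Therefore
\[
K>s^2v+T/v+Z\ge s^2v+(T+1)/v .
\]
This forces $v<v_+$ and hence $Z>Z_+$, a contradiction.

Two profiles $U^1,U^2$ can therefore be translated so that their constants $c_{U'}$ agree. Then $Y=U^1-U^2$ is $o(e^{k_2y})$ at $+\infty$. With superscripts $1,2$ as labels,
\[
v^1e^{\phi^1}-v^2e^{\phi^2}=e^{\phi^1}(v^1-v^2)+v^2\big(Y_2+\tfrac12\la^2(E^1+E^2)Y_3\big).
\]
So $Y$ solves a system of the type in Lemma \ref{cone}, and $Y\equiv0$.
\end{proof}

\subsection{Existence}

For an open set $N$, call a point of $\partial N$ a \emph{strict exit point} if its orbit lies outside $\overline N$ for all small negative times. We use the following form of Wa\.zewski's principle.

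\begin{lemma}\label{waz}
Let $\mathcal O\subset\Omega$ be open and backward invariant, and let $N\subset\mathcal O$ be open. Let $\Sigma_1,\Sigma_2$ be disjoint and relatively closed in $\mathcal O$. Assume that whenever a backward orbit from $N$ first meets $\partial N$, it does so at a strict exit point in $\Sigma_1\cup\Sigma_2$. Suppose an arc with interior in $N$ joins a strict exit point in $\Sigma_1$ to a strict exit point in $\Sigma_2$. Then the backward orbit of some interior point of the arc stays in $N$.
\end{lemma}

\begin{proof}
Otherwise every point of the arc has a finite exit time, which is zero at the endpoints. Since exits are strict, the exit time and exit point are continuous. The arc is then mapped continuously into $\Sigma_1\cup\Sigma_2$ and its image meets both sets. This contradicts connectedness.
\end{proof}

The local stable manifold of $U_+$ is tangent to the span of $e_+(k_1)$ and $e_+(k_2)$. It is thus a graph
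\begin{equation}\label{graph}
E=\frac{(w-w_+)+(\la^2k_1k_2+v_+)(Z-Z_+)}{\la^2(k_1+k_2)}+O\big(|w-w_+|^2+|Z-Z_+|^2\big).
\end{equation}
For small $\delta>0$, let $\mathcal A_\delta$ be the arc on this graph lying over the quarter circle
\[
|w-w_+|^2+|Z-Z_+|^2=\delta^2,\qquad w\le w_+,\quad Z\ge Z_+ .
\]
By \eqref{graph}, $E>0$ at the endpoint with $Z=Z_+$, and $E<0$ at the endpoint with $w=w_+$.

An orbit on which $w$ is constant is an equilibrium. So \eqref{Lyap} gives $H<H_+:=H(U_+)$ on $\mathcal A_\delta$. By LaSalle's principle, \emph{any backward orbit from $\mathcal A_\delta$ that is relatively compact in $\Omega$ converges to $U_-$}, and hence defines a profile.

\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(i)}]
Let $\mathcal O=\{H<H_+\}$ and $C_0=H_++T\log v_+$. At points of $\mathcal O$ with $v\le v_+$ we have $Kv\ge s^2v^2/2$, and therefore
\begin{equation}\label{phib}
\phi\le C_0+vZ\le C_0+1+\la^2E' .
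\end{equation}
Fix $Z^*>\max\{Z_-,e^{C_0+1}\}$ and put
\[
N=\mathcal O\cap\{v<v_+,\ Z_+<Z<Z^*\}.
\]
Inside $\mathcal O\cap\overline N$, define
\[
\Sigma_1=\{Z=Z_+\},\qquad\Sigma_2=\{v=v_+\}\cup\{Z=Z^*\}.
\]
These sets are disjoint, because $v=v_+$ and $Z=Z_+$ imply $H-H_+=\phi-\log Z\ge0$.

Suppose a backward orbit from $N$ first meets $\partial N$. There are three cases.
\begin{itemize}
\item If $v=v_+$, then $\mu sw'=Z_+-Z<0$.
\item If $Z=Z_+$, then $E\ge0$. If $E=0$, then $\la^2E'=vZ_+-1<0$.
\item If $Z=Z^*$, then $E\le0$. Also $E'>0$, by \eqref{phib} and $\phi\ge\log Z$.
\end{itemize}
In each case the exit is strict. The endpoints of $\mathcal A_\delta$ are strict exit points in $\Sigma_1$ and $\Sigma_2$. So Lemma \ref{waz} gives a backward orbit from $\mathcal A_\delta$ that stays in $N$.

On $N$, the function $\phi$ is bounded, by \eqref{phib} and $\phi\ge\log Z_+$. Hence $E$ is bounded too. It remains to bound $v$ from below along the orbit. If $T>0$, this follows from $H<H_+$. If $T=0$, then $|w'|\le C$ on $N$, and there is $v_\flat>0$ such that $\la^2E'\le-1/2$ wherever $v\le v_\flat$. Since $E$ is bounded, the intervals on which $v\le v_\flat$ have bounded length. So $w$ is bounded below.

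The orbit is thus relatively compact in $\Omega$ and defines a profile. Uniqueness is Proposition \ref{uniq}.
\end{proof}

\subsection{Monotonicity}

Put $\rho=1-v_-/v$, $z=1-v_-Z$ and $a=\mu sv_-^{3/2}/\la$. In this subsection, primes on $\rho$ and $z$ denote derivatives in $\xi=\sqrt{v_-}\,y/\la$. System \eqref{ODE} becomes
\begin{equation}\label{rz}
a\rho'=z-b\rho-\rho z-T\rho^2,\qquad(1-\rho)z''=z-\rho-\tfrac12(z')^2 .
\end{equation}
The equilibria are $\rho=z=0$ and $\rho=z=\rho_+:=(1-b)/(1+T)\in(0,1)$.

\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(ii)}]
Since $\la\le\la_*$, there is $\ka>0$ with
\begin{equation}\label{kappa}
\ka^2\le\tfrac12,\qquad(a\ka+b)(1-\ka^2)\ge1 .
\end{equation}
For $0\le z\le\rho_+$ define
\[
\varrho(z)=(1-\ka^2)z+d(z),\qquad d(z)=\frac{\ka^2(\frac12-\ka^2)z^2}{1-\ka^2z}.
\]
Note that $z\,\partial_zd\ge2d\ge0$. We apply Lemma \ref{waz} with $\mathcal O=\Omega\setminus\{U_\pm\}$ and
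\[
N=\{0<\rho<\rho_+,\ 0<z<\rho_+,\ 0<z'<\ka z\}.
\]
Inside $\mathcal O\cap\overline N$, define
\[
\Sigma_1=\{\rho=0\}\cup\{z'=0,\ \rho\le z\},\qquad
\Sigma_2=\{\rho=\rho_+\}\cup\{z'=\ka z,\ \rho\ge\varrho(z)\}.
\]
A common point of $\Sigma_1$ and $\Sigma_2$ would be an equilibrium, so they are disjoint.

Suppose a backward orbit from $N$ first meets $\partial N$. There $z<\rho_+$, because $z$ decreases backward. Also $z>0$. Indeed, $z=0$ would give $z'=0$, $\rho>0$ and $z''<0$, and such a point cannot be reached backward from $\{z'>0\}$. Four faces remain.
\begin{itemize}
\item If $\rho=0$, then $a\rho'=z>0$.
\item If $\rho=\rho_+$, then $a\rho'=(1-\rho_+)(z-\rho_+)<0$.
\item If $z'=0$, then $z''\ge0$, that is, $\rho\le z$. In case of equality,
\[
a(1-\rho)z'''=-a\rho'=-(1+T)z(\rho_+-z)<0 .
\]
\item If $\zeta:=z'-\ka z=0$, then $\zeta'\le0$. On this face,
\[
(1-\rho)\zeta'=(1-\ka^2z)(\varrho(z)-\rho),
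\]
so $\rho\ge\varrho(z)$. In case of equality, $\zeta''$ has the sign of
\[
a(\ka z\,\partial_z\varrho-\rho')=\big[(a\ka+b)(1-\ka^2)-1\big]z+(a\ka z\,\partial_zd+bd)+\varrho z+T\varrho^2 .
\]
This is positive, by \eqref{kappa} and $2a\ka+b>0$.
\end{itemize}
In each case the point is a strict exit point in $\Sigma_1\cup\Sigma_2$.

Take the part of $\mathcal A_\delta$ between the endpoint with $w=w_+$ and the nearest zero of $E$. For small $\delta$ its interior lies in $N$, and the first endpoint is a strict exit point in $\Sigma_2$. At the zero of $E$, \eqref{graph} gives $Z-Z_+\ge c\delta$. On the stable manifold,
\[
E'=(k_1+k_2)E-k_1k_2(Z-Z_+)+O(\delta^2).
\]
So $E'<0$ there, that is, $z''>0$. This endpoint is a strict exit point in $\Sigma_1$.

Since $\overline N$ is compact in $\Omega$, we obtain a profile that lies in $N$ up to a point of $\mathcal A_\delta$. By uniqueness it is the same orbit for every $\delta$. Letting $\delta\to0$, we see that the entire profile lies in $N$. Thus $\phi'=vE<0$ and $v>v_-$. Finally,
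\[
\mu sw''+(s^2v-T/v)w'=-E>0 .
\]
If $w'(y_0)\le0$, this gives $w'<0$ on $(-\infty,y_0)$, and so $v<v_-$ there. Hence $w'>0$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(iii)}]
Apply \eqref{asy} to $U'$ at $-\infty$. If the unstable eigenvalues of $J_-$ are not real, then $w'$ and $Z'=E$ change sign infinitely often, because the first two entries of $e_-(k)$ are nonzero. If they are real, the direction of $U'$ tends to that of $\pm e_-(k)$ for a root $k>0$. Then $w'>0>Z'$ requires $\la^2k^2<v_-$.

With $\ka=\la k/\sqrt{v_-}$, the equation $P_-(k)=0$ reads $(a\ka+b)(1-\ka^2)=1$. Monotonicity thus requires a solution $\ka\in(0,1)$ of
\[
a=h(\ka):=\frac1\ka\Big(\frac1{1-\ka^2}-b\Big).
\]
The function $\ka^2h'(\ka)=b+(3\ka^2-1)/(1-\ka^2)^2$ is increasing on $(0,1)$. It equals $b-1<0$ at $0$ and $b+2$ at $1/\sqrt2$. So for $b\ge-2$ the minimum of $h$ on $(0,1)$ is attained in $(0,1/\sqrt2]$, and there is no solution in $(0,1)$ when $\la>\la_*$.

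If $b\ge0$, every positive root lies in $(0,1)$, so the unstable eigenvalues are not real for $\la>\la_*$. For any $b\ge-2$, they form a double root with $\ka\in(0,1)$ at $\la=\la_*$. Hence they are not real for slightly larger $\la$.
\end{proof}

\subsection{Transversality}

We now restore the bars and write $J(y)=f'(\bar U(y))$. Let $I=(-1,1)$, fix $0\le\chi\in C_c^\infty(I)$ with $\chi\not\equiv0$, and put
\[
\om(y)=e^{-\theta(|y|-1)_+}.
\]

\begin{proposition}\label{trans}
Suppose the profile for $\la_0$ is monotone. There are positive constants $C_1,\theta,C,c$, with $C_1\theta\le1/2$, such that for $\la$ near $\la_0$ a suitable translate of the profile satisfies
\begin{gather}
\|Y\|_{H^1}\le C_1\big(\|Y'-JY\|+|\ip{Y_1}\chi|\big)\quad\text{for all }Y\in H^1(\R;\R^3),\label{lin}\\
|\bar U'|+|\bar U''|\le C\om^2,\qquad \bv'\ge c,\quad\bp'\le-c\quad\text{on }I,\label{dec}\\
\bv'\ge-\eta\,\om^2,\qquad\bp'\le\eta\,\om^2\quad\text{on }\R.\label{almost}
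\end{gather}
Here $\eta=\eta(\la)\ge0$ tends to $0$ as $\la\to\la_0$.
\end{proposition}

\begin{proof}
We use Palmer's theorem \cite{Pa,KP}. If $J$ has hyperbolic limits $J_\pm$, then $\partial_y-J:H^1\to L^2$ is Fredholm, and its index is the dimension of the unstable space of $J_-$ minus that of $J_+$. Here the index is $2-1=1$. By Lemma \ref{cone} the kernel is spanned by $\bar U'$, so the operator is onto. At $\la_0$ we have $\ip{\bar w'}\chi>0$. Therefore
\[
Y\mapsto[Y'-JY,\ip{Y_1}\chi]
\]
is an isomorphism from $H^1$ onto $L^2\times\R$.

The states $U_\pm$ do not depend on $\la$. The implicit function theorem gives profiles $\bar U_\la$ with $\bar U_\la-\bar U_{\la_0}\to0$ in $H^1$, hence in $C^1_b$ by \eqref{ODE}. So \eqref{lin} holds with a uniform constant.

The equilibria are uniformly hyperbolic, and $\bar U_\la$ stays uniformly close to them for large $|y|$. Thus $|\bar U_\la'|+|\bar U_\la''|\le Ce^{-4\theta|y|}$ for some $\theta>0$, which we may decrease. Combining this decay with uniform convergence gives
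\[
\sup_\R\,\om^{-2}\big(|\bv_\la'-\bv_{\la_0}'|+|\bp_\la'-\bp_{\la_0}'|\big)\to0 .
\]
This proves \eqref{dec} and \eqref{almost}.
\end{proof}

\section{Dynamical stability of shock profiles}\label{sec3}

In this section all constants are uniform for $\la$ near $\la_0$. We work in the variables $(t,x)$. Barred functions and the weights $\om,\chi$ are evaluated at $y=x-st-X(t)$, so on them $\partial_t=-\sigma\partial_x$ with $\sigma=s+\dot X$. A tilde denotes the difference between a quantity and its barred value. The size of the perturbation is
\[
\CN=\|\tv\|_{H^j}+\|\tu\|_{H^1}.
\]

\subsection{Reformulation}

Set
\begin{equation}\label{BM}
\beta=e^{-\phi},\qquad\alpha=v\beta,\qquad
B=\alpha-\la^2\partial_x\beta\partial_x,\qquad M=T/v^2+B^{-1}.
\end{equation}
For small $\CN$, Lemma \ref{poisson} in the Appendix gives
\begin{equation}\label{pM}
\|\tilde Z\|_{H^3}+\|\tilde\phi\|_{H^2}\lesssim\CN,\qquad p_t=-Mv_t,\qquad p_x=-Mv_x .
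\end{equation}
The operator $B$ is self-adjoint and positive, and $B^{-1}$ is bounded from $H^{-1}$ to $H^1$ and from $L^2$ to $H^2$.

Introduce the fluxes
\[
F=sv+u-(sv_-+u_-),\qquad
\Gamma=su-p+\mu\frac{u_x}v-\Big(su_--\frac{T+1}{v_-}\Big),
\]
and $G=\Gamma-\mu F_x/v$. Thus $\Gamma$ is an effective viscous flux. Up to a constant, $G=s(u-\mu w_x)-p$ is the flux of the effective velocity $u-\mu w_x$, which obeys $(u-\mu w_x)_t=-p_x$.

All three fluxes are independent of $X$ and vanish on every translate of the profile. In particular,
\begin{equation}\label{fluxpert}
F=s\tv+\tu,\qquad G=s\tu-\mu s\tilde w_x-\tilde p,\qquad\Gamma=s\tu-\tilde p+\Pi,
\end{equation}
where $\Pi=\mu(u_x/v-\bu'/\bv)$. From \eqref{NSP} and \eqref{pM} we obtain the exact equations
\begin{equation}\label{flux}
F_t=\Gamma_x=G_x+\mu(F_x/v)_x,\qquad G_t=MF_x .
\end{equation}
At each fixed time, $U=[w,Z,E]$ solves the profile equation with a source:
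\begin{equation}\label{forced}
U_x=f(U)+\frac{sF-G}{\mu s}\,\mathbf e,\qquad\mathbf e=[1,0,0].
\end{equation}

We define the shift by
\begin{equation}\label{orth}
\ip{\tilde w}\chi=0 .
\end{equation}
Since $\ip{\bar w'}\chi\ge c$, the implicit function theorem determines a $C^1$ function $X$ as long as $\CN$ is small. Differentiating \eqref{orth} gives
\begin{equation}\label{Xdot}
\dot X=-\frac{\ip{F_x/v}\chi}{\ip{w_x}\chi},\qquad|\dot X|\lesssim\|F_x\|\lesssim\CN .
\end{equation}
We may therefore assume $s/2\le\sigma\le2s$. Finally, define the dissipation by
\[
\CD_1=\|F_x\|^2+\|\Gamma_x\|^2+\|\om\Gamma\|^2,\qquad
\CD=\CD_1+\|\om F\|^2+(j-1)\|\om G_x\|^2 .
\]

\subsection{A priori estimates}

\begin{proposition}\label{apriori}
There is $\vep_1>0$ such that the following holds for $\la$ sufficiently close to $\la_0$. If a solution satisfies \eqref{orth} and $\CN\le\vep_1$ on $[0,t_1]$, then
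\[
\CN(t)^2+\int_0^t\CD\,d\tau\le C\CN(0)^2\qquad(0\le t\le t_1),
\]
with $C$ independent of $t_1$.
\end{proposition}

The lemmas below are proved under these assumptions. We use the following terminology.
\begin{itemize}
\item We write $f\equiv g$ if $\|f-g\|\lesssim\CD^{1/2}$.
\item A function $f$ is \emph{slow} if $\|f\|_{H^1}\lesssim\CN$ and $\|f_x\|+\|\om f\|\lesssim\CD^{1/2}$.
\item A \emph{coefficient} is a bounded function $\gamma(y)$ with $|\gamma'|\lesssim\om^2$.
\end{itemize}
Smooth functions of $\bar U$ are coefficients. Two coefficients that we need are
\[
m=\frac{T+1}{\bv^2},\qquad\psi(y)=\int_{-\infty}^y\om^2 .
\]
Slow functions are closed under sums, products and multiplication by coefficients. For slow $f_1,f_2,f_3$, the inequalities $\|f\|_{L^\infty}\lesssim\|f\|_{H^1}$ and $\|f\|_{L^6}^3\lesssim\|f\|^2\|f_x\|$ give
\begin{equation}\label{prod}
\|(\gamma f_1f_2)_x\|\lesssim\CN\CD^{1/2},\qquad\|f_1f_2f_3\|\lesssim\CN^2\CD^{1/2}.
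\end{equation}

We first show that the fluxes control the perturbation.

\begin{lemma}\label{coer}
We have $\CN\approx\|F\|_{H^1}+\|G\|_{H^{j-1}}$. The function $\tu$ is slow, and so is $\Theta(U)-\Theta(\bar U)$ for every smooth $\Theta$ on $\Omega$. Moreover $\|\tu_x\|_{H^1}\lesssim\CD^{1/2}$, and
\begin{equation}\label{equiv}
G\equiv\Gamma\equiv S:=s\tu-(T+1)\Big(\frac1v-\frac1\bv\Big),\qquad\alpha-\bar\alpha\equiv v^2-\bv^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=U-\bar U$ and $R=sF-G$. By \eqref{pM} we have $\|Y\|_{H^1}\lesssim\CN$, and by \eqref{forced},
\[
Y_x-JY=\frac R{\mu s}\mathbf e+O(\CN|Y|).
\]
So \eqref{lin} and \eqref{orth} give $\|Y\|_{H^1}\lesssim\|R\|$. If $j=2$, differentiating \eqref{forced} also gives $\|Y\|_{H^2}\lesssim\|R\|_{H^1}$. Together with \eqref{fluxpert}, this proves the equivalence of norms.

Next apply \eqref{lin} to $\om Y$. Since $\om=1$ on $I$, $|\om'|\le\theta\om$ and $C_1\theta\le1/2$, we get
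\[
\|\om Y\|\lesssim\|\om R\|\lesssim\CD^{1/2}.
\]
To estimate $Y_x$, write $R=R_1+\mu F_x/v$ with $R_1=sF-\Gamma$, and put
\[
V=Y_x-\frac{F_x}{sv}\mathbf e=f(U)-f(\bar U)+\frac{R_1}{\mu s}\mathbf e .
\]
Differentiating the last expression gives
\[
V_x=f'(U)Y_x+(f'(U)-J)\bar U'+\frac{(R_1)_x}{\mu s}\mathbf e .
\]
Hence
\[
|V_x-JV|\lesssim\CN|V|+|F_x|+\om|Y|+|(R_1)_x|,\qquad|\ip{V_1}\chi|\lesssim\|\om Y\|+\|\om R_1\| .
\]
Now \eqref{lin} yields $\|V\|\lesssim\CD^{1/2}$, and so $\|Y_x\|\lesssim\CD^{1/2}$. Thus $Y$ is slow. The same follows for $\Theta(U)-\Theta(\bar U)$ and for $\tu=F-s\tv$.

The definition of $\Pi$ gives $\Pi\equiv0$, and \eqref{fluxpert} gives $\Pi_x\equiv0$. Since $\tu_x=v\Pi/\mu+\bu'\tv/\bv$, we obtain $\|\tu_x\|_{H^1}\lesssim\CD^{1/2}$.

Finally, $\tilde E=\tilde Z_x\equiv0$ and $\tilde E_x\equiv0$. The identities
\[
Z=\frac{1+\la^2E_x}v-\frac{\la^2E^2}2,\qquad v^2=\alpha(1+\la^2E_x)
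\]
then give $\tilde Z\equiv1/v-1/\bv$ and $\alpha-\bar\alpha\equiv v^2-\bv^2$. With \eqref{fluxpert}, this proves \eqref{equiv}.
\end{proof}

We shall use two multipliers:
\[
g=\bar M^{-1}G,\quad q=\bar B^{-1}g,\qquad\text{and}\qquad g^\flat=\psi G/m,\quad q^\flat=\bar B^{-1}g^\flat .
\]
If $T>0$, then $\bar M$ is an isomorphism of $L^2$. If $T=0$, then $q=G\in H^1$ and $g=\bar BG\in H^{-1}$, and terms with a factor $T$ are to be omitted. In both cases,
\begin{equation}\label{Gq}
G=Tg/\bv^2+q,\qquad\ip gG\approx\|G\|_{H^{j-1}}^2 .
\end{equation}

\begin{lemma}\label{mult}
We have
\[
q\equiv\frac S{m\bv^2},\qquad g^\flat\equiv\frac{\psi S}m,\qquad q^\flat\equiv\frac{\psi S}{m\bv^2},\qquad\bar Mg^\flat\equiv\psi G .
\]
If $T>0$, then also $g\equiv S/m$ and $q_x\equiv0$.
\end{lemma}

\begin{proof}
Let $f$ be slow. Since $\bar\alpha/\bv^2-1=O(\om^2)$, the function
\[
\bar B(f/\bv^2)-f=(\bar\alpha/\bv^2-1)f-\la^2\big(\bar\beta(f/\bv^2)_x\big)_x
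\]
has $H^{-1}$ norm $O(\CD^{1/2})$. Hence
\begin{equation}\label{helm}
\|\bar B^{-1}f-f/\bv^2\|_{H^1}\lesssim\CD^{1/2},\qquad\bar Mf\equiv mf .
\end{equation}
The operators involved are bounded on $L^2$, so \eqref{helm} remains true when $f\equiv f_0$ with $f_0$ slow, provided $f$ is replaced by $f_0$ in $f/\bv^2$. By \eqref{equiv}, this proves the claims on $g^\flat$ and $q^\flat$.

If $T>0$, then
\[
g-S/m=\bar M^{-1}\big(G-\bar M(S/m)\big)\equiv0,
\]
and \eqref{helm} gives the claims on $q$. If $T=0$, then $q=G\equiv S$ and $m\bv^2=1$.
\end{proof}

The nonlinear terms in the estimates below are
\[
\CI=\ip g{(M-\bar M)F_x},\qquad\CI^\flat=\ip{g^\flat}{(M-\bar M)F_x}.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{cubic}
There are functionals $\mathcal C$ and $\mathcal C^\flat$, both of size $O(\CN^3)$, such that
\[
\CI=\frac{d\mathcal C}{dt}+O(\CN\CD),\qquad\CI^\flat=\frac{d\mathcal C^\flat}{dt}+O(\CN\CD).
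\]
\end{lemma}

We now derive the basic energy estimate. It is the only place where the sign of the profile derivatives enters.

\begin{lemma}\label{E1}
The functional $\CE_1=\frac12\|F\|^2+\frac12\ip{\bar M^{-1}G}G$ satisfies
\[
\CE_1'+c\big(\|F_x\|^2+\|G\|_{L^2(y\in I)}^2\big)\le\CI+C\eta\CD .
\]
\end{lemma}

\begin{proof}
By \eqref{flux},
\[
\frac12\frac d{dt}\|F\|^2=-\ip{F_x}G-\mu\int\frac{F_x^2}v\,dx,\qquad\ip g{G_t}=\ip G{F_x}+\CI .
\]
Since $\bar M_t=(T/\bv^2)_t-\bar B^{-1}\bar B_t\bar B^{-1}$, we also have
\begin{equation}\label{Gid}
\frac12\frac d{dt}\ip{\bar M^{-1}G}G=\ip g{G_t}-\sigma\mathcal G,
\end{equation}
where
\[
\mathcal G=\int\Big(\frac{T\bv'}{\bv^3}g^2+\frac{\bar\alpha'}2q^2+\frac{\la^2\bar\beta'}2q_x^2\Big)dx .
\]
For $T=0$, identity \eqref{Gid} follows directly by differentiating $\ip{\bar BG}G$. Adding the identities gives
\[
\CE_1'+\mu\int\frac{F_x^2}v\,dx+\sigma\mathcal G=\CI .
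\]
Here $\bar\beta'=-\bar\beta\bp'$ and $\bar\alpha'=\bar\beta(\bv'-\bv\bp')$. So $\mathcal G\ge0$ for a monotone profile. In general, \eqref{dec}, \eqref{almost} and \eqref{Gq} give
\[
\mathcal G\ge c\|G\|^2_{L^2(y\in I)}-C\eta\big(T\|\om g\|^2+\|\om q\|^2+\|\om q_x\|^2\big).
\]
The bracket is $O(\CD)$ by Lemma \ref{mult}; for $T=0$, the term $\|\om q_x\|^2=\|\om G_x\|^2$ is part of $\CD$.
\end{proof}

Next we recover the dissipation of $\Gamma_x$.

\begin{lemma}\label{E2}
The functional $\CE_2=\ip{F_x}G+\frac\mu2\int F_x^2/v\,dx$ satisfies
\[
\CE_2'+\|\Gamma_x\|^2\le C\|F_x\|^2+C\CN\CD .
\]
\end{lemma}

\begin{proof}
We have $2\mu\CE_2=\int v(\Gamma^2-G^2)\,dx$. By \eqref{flux},
\[
\Gamma_t=MF_x+\mu\Gamma_{xx}/v-\mu u_xF_x/v^2 .
\]
The chain rule applies, since $\Gamma\in L^2_tH^1$, $\Gamma_t\in L^2_tH^{-1}$ and $v_t\in L^2_tH^1$. Using $\Gamma-G=\mu F_x/v$, we find
\[
\CE_2'+\|\Gamma_x\|^2=\ip{F_x}{MF_x}-\frac\mu2\int\frac{u_xF_x^2}{v^2}\,dx .
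\]
Now $M$ and $\bu'$ are bounded, and $\|\tu_x\|_{L^\infty}\|F_x\|^2\lesssim\CN\CD$ by Lemma \ref{coer}.
\end{proof}

The last estimate supplies the remaining localized terms.

\begin{lemma}\label{E3}
The functional $\CE_3=\frac12\int\psi\big(F^2+G^2/m+(j-1)G_x^2\big)dx$ satisfies
\[
\CE_3'+c\CD\le C\CD_1+\CI^\flat .
\]
\end{lemma}

\begin{proof}
By \eqref{flux} and $\psi'=\om^2$,
\begin{align*}
\CE_3'+\frac\sigma2\big(\|\om F\|^2+(j-1)\|\om G_x\|^2\big)
={}&-\frac\sigma2\int(\psi/m)'G^2\,dx+\ip{\psi F}{\Gamma_x}\\
&+\ip{\bar Mg^\flat}{F_x}+\CI^\flat+(j-1)\ip{\psi G_x}{(MF_x)_x}.
\end{align*}
The first term on the right is $O(\|\om G\|^2)=O(\CD_1)$. Integration by parts and Lemma \ref{mult} give
\begin{align*}
\ip{\psi F}{\Gamma_x}&=-\ip{\om F}{\om\Gamma}-\ip{\psi G}{F_x}-\mu\int\psi F_x^2/v\,dx,\\
\ip{\bar Mg^\flat}{F_x}&=\ip{\psi G}{F_x}+O(\CD^{1/2}\|F_x\|).
\end{align*}
The terms $\ip{\psi G}{F_x}$ cancel.

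If $j=2$, then $M=B^{-1}$, and $\|G_x\|_{H^{-1}}\lesssim\CD^{1/2}$ because $G\equiv S$ and $S$ is slow. So the last term is bounded by
\[
\|G_x\|_{H^{-1}}\|\psi(B^{-1}F_x)_x\|_{H^1}\lesssim\CD^{1/2}\|F_x\| .
\]
Thus the right-hand side is at most $\CI^\flat+C\CD_1^{1/2}\CD^{1/2}$, and Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
We have $\CE_2\ge c\|F_x\|^2-C\|G\|^2$. So for small fixed $\nu_1>0$, Lemma \ref{coer} and \eqref{Gq} give $\CE_1+\nu_1\CE_2\approx\CN^2$.

The elementary inequality $\|\om\Gamma\|\lesssim\|\Gamma\|_{L^2(y\in I)}+\|\Gamma_x\|$ shows that
\[
\CD_1\lesssim\|F_x\|^2+\|\Gamma_x\|^2+\|G\|^2_{L^2(y\in I)} .
\]
Hence, for $\nu_1$ small, Lemmas \ref{E1} and \ref{E2} yield
\[
(\CE_1+\nu_1\CE_2)'+c\CD_1\le\CI+C(\eta+\CN)\CD .
\]
Now choose $\nu_2>0$ so small that $\nu_2$ times the term $C\CD_1$ of Lemma \ref{E3} is absorbed, and set
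\[
\CE=\CE_1+\nu_1\CE_2+\nu_2\CE_3-\mathcal C-\nu_2\mathcal C^\flat .
\]
For small $\vep_1$ we have $\CE\approx\CN^2$. By Lemma \ref{cubic},
\[
\CE'+c\CD\le C(\eta+\CN)\CD .
\]
Take $\vep_1$ and $|\la-\la_0|$ small enough to absorb the right-hand side, and integrate in time.
\end{proof}

\subsection{Global existence and large time behavior}

\begin{proof}[Proof of Theorem \ref{thm2}\,{\rm(i)}]
By Lemma \ref{poisson}, the electric force $-Z_x$ depends smoothly on the perturbation of $v$, as a map from $H^1$ to $H^2$. The usual contraction argument for the Lagrangian Navier--Stokes equations therefore gives a unique local solution for data near any translate of the profile in $H^1\times H^1$. The lifespan is uniform, and the perturbation of $u$ lies in $C_tH^1\cap L^2_tH^2$. When $T=0$, the equation $(u-\mu w_x)_t=-Z_x$ propagates the $H^2$ regularity of $v$.

Condition \eqref{orth} at $t=0$ gives $|X(0)|+\CN(0)\lesssim\vep$. Proposition \ref{apriori} and a continuity argument then give a global solution. Estimate \eqref{mainest} follows from Lemma \ref{coer}, \eqref{pM} and \eqref{Xdot}.

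The perturbation satisfies
\begin{equation}\label{pert}
\tv_t=\tu_x+\dot X\bv',\qquad\tu_t=(\Gamma-s\tu)_x+\dot X\bu' .
\end{equation}
So $[\tv_t,\tu_t]\in L^2(0,\infty;L^2)$. Since $[\tv,\tu]$ is bounded in $H^1$, it is uniformly continuous in time with values in $L^\infty$. Moreover $\|[\tv,\tu]\|_{L^\infty}^4\lesssim\CN^2\CD$ is integrable in time. Hence $\|[\tv,\tu]\|_{L^\infty}\to0$.

By \eqref{ZE},
\[
\la^2\tilde Z_{xx}-\tfrac12\la^2v(E+\bar E)\tilde Z_x-v\tilde Z=e^{\bp}\tv .
\]
The maximum principle gives $\|\tilde Z\|_{L^\infty}\lesssim\|\tv\|_{L^\infty}\to0$. Interpolation with \eqref{pM} gives $\|\tilde E\|_{L^\infty}\to0$, and hence $\|\tilde\phi\|_{L^\infty}\to0$. Finally, integrating by parts in \eqref{Xdot} gives $|\dot X|\lesssim\|F\|_{L^\infty}\to0$. This proves \eqref{LT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}\,{\rm(ii)}]
In this proof, barred functions are evaluated at $x-st$, and hats denote differences from them. The functions $\tv,\tu,\om$ keep their previous meaning. Put
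\[
\Phi=\Phi_0+\int_0^t\hat u\,d\tau,\qquad\Lambda=\Psi_0-\mu\hat w(0)-\int_0^t\hat p\,d\tau .
\]
Then $\Phi_x=\hat v$ and $\Lambda_x=\hat u-\mu\hat w_x$. Moreover
\[
\Phi_t=\Lambda_x+\mu\hat w_x,\qquad\Lambda_t=\bar M\hat v-Q,\qquad Q:=\hat p+\bar M\hat v .
\]
Let $g=\bar M^{-1}\Lambda$ and $q=\bar B^{-1}g$. The computation of Lemma \ref{E1}, with $\sigma=s$ and $\mathcal G\ge0$, gives
\begin{equation}\label{anti}
\frac12\frac d{dt}\big(\|\Phi\|^2+\ip g\Lambda\big)+\mu\ip{\hat v}{\hat w}\le|\ip gQ| .
\end{equation}

Suppose $|X|+\|\Lambda\|\le\delta$ on a time interval starting at $0$, with $\delta$ small. By part (i),
\[
\|\hat v\|_{H^1}+\|\Lambda\|_{H^1}\lesssim\vep_0+\delta .
\]
Equation \eqref{ZE} gives
\[
\bar B\hat Z+\hat v=O(\hat v^2+\hat Z^2+\hat Z_x^2),
\]
and in particular $\|\hat Z\|_{H^1}\lesssim\|\hat v\|$. Since $Q=T\,O(\hat v^2)+\bar B^{-1}(\bar B\hat Z+\hat v)$, we get
\[
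|\ip gQ|\lesssim\big(T\|g\|_{L^\infty}+\|q\|_{L^\infty}\big)\|\hat v\|^2\lesssim\|\Lambda\|_{H^1}\|\hat v\|^2 .
\]
Here we used $\|q\|_{H^1}^2\lesssim\ip g\Lambda\lesssim\|\Lambda\|_{H^1}^2$ and $Tg=\bv^2(\Lambda-q)$. So \eqref{anti} yields
\[
\|\Phi\|^2+\|\Lambda\|^2+\int_0^t\|\hat v\|^2d\tau\lesssim\vep_0^2 .
\]

Testing $\hat v-\tv=\bv(\cdot-X)-\bv$ against $\chi(x-st)$ gives
\[
|X|\lesssim\min\{\|\Phi\|,\|\hat v\|\}+\|\om\tv\| .
\]
Thus $|X|+\|\Lambda\|\lesssim\vep_0$. For $\vep_0$ small compared with $\delta$, these bounds therefore hold for all time. The last inequality and \eqref{mainest} show that $X\in L^2(0,\infty)$. Since $\dot X$ is bounded, $X(t)\to0$.
\end{proof}

\section{Appendix}

\subsection{The Poisson equation}

\begin{lemma}\label{poisson}
If $\|\tv\|_{H^1}$ is small, the Poisson equation has a unique solution with $\tilde\phi\in H^2$. The map $\tv\mapsto\tilde Z$ is smooth from $H^1$ to $H^3$, and \eqref{pM} holds.
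\end{lemma}

\begin{proof}
Write \eqref{ZE} as
\[
\la^2Z_{xx}=v(Z+\la^2Z_x^2/2)-1 .
\]
Its linearization is
\[
\la^2\delta Z_{xx}-\la^2\phi_x\,\delta Z_x-v\,\delta Z=e^\phi\,\delta v .
\]
After multiplication by $e^{-\phi}$, this is $B\,\delta Z=-\delta v$. Since $\bar B:H^3\to H^1$ is an isomorphism, the implicit function theorem gives $\tilde Z$ and its bound.

The function $\phi=\log(Z+\la^2Z_x^2/2)$ satisfies $\phi_x=vZ_x$, so it solves the Poisson equation. It is unique by the maximum principle. Differentiating the equation for $Z$ in $t$ and in $x$ gives $BZ_t=-v_t$ and $BZ_x=-v_x$.
\end{proof}

\subsection{The cubic terms}

\begin{proof}[Proof of Lemma \ref{cubic}]
By Lemma \ref{mult}, both pairs of multipliers satisfy $q\equiv\gamma S/\bv^2$ and, if $T>0$, $g\equiv\gamma S$. The coefficient $\gamma$ is $1/m$ for the first pair and $\psi/m$ for the second. We use only these properties, so it suffices to treat $\CI$.

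\medskip\noindent\underline{Step 1}. We reduce $\CI$ to a local expression. Let $r=B^{-1}F_x$, so that $\|r\|_{H^2}\lesssim\CD^{1/2}$. The identity $B^{-1}-\bar B^{-1}=-\bar B^{-1}(B-\bar B)B^{-1}$ gives
\[
\CI=T\int\Big(\frac1{v^2}-\frac1{\bv^2}\Big)gF_x\,dx-\int(\alpha-\bar\alpha)\,q\,r\,dx-\la^2\int(\beta-\bar\beta)\,q_xr_x\,dx .
\]
The last integral is at most
\[
\|q_x\|_{H^{-1}}\|(\beta-\bar\beta)r_x\|_{H^1}\lesssim\CN\CD .
\]
In the first integral we replace $g$ by $\gamma S$. In the second we replace $q$ by $\gamma S/\bv^2$, and then $\alpha-\bar\alpha$ by $v^2-\bv^2$, using \eqref{equiv}. Each replacement costs $O(\CN\CD)$, because slow functions are $O(\CN)$ in $L^\infty$.

Put $f_*=\gamma(v^2-\bv^2)S/(\alpha\bv^2)$. This is a product of two slow functions. Since $\alpha r=F_x+\la^2(\beta r_x)_x$, the second integral has become
\[
\int f_*\alpha r\,dx=\int f_*F_x\,dx-\la^2\int(f_*)_x\beta r_x\,dx=\int f_*F_x\,dx+O(\CN\CD),
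\]
by \eqref{prod}.

Now expand in the perturbation, using $S=s\tu+m\tv+O(\tv^2)$. By \eqref{prod}, any term with three slow factors and the factor $F_x$ is $O(\CN^2\CD)$. Hence
\[
\CI=\int\gamma_0\,\tv\,(s\tu+m\tv)(s\tv_x+\tu_x)\,dx+O(\CN\CD),
\]
where $\gamma_0=-2\gamma\big(T/\bv^3+1/(\bv\bar\alpha)\big)$ is a coefficient.

\medskip\noindent\underline{Step 2}. We identify the time derivative. Integrate by parts, using
\[
\tv^2\tv_x=\tfrac13(\tv^3)_x,\qquad\tv\tu\tv_x=\tfrac12\tu(\tv^2)_x,\qquad\tv\tu\tu_x=\tfrac12\tv(\tu^2)_x .
\]
When the derivative falls on a coefficient, the result is bounded by $C\int\om^2|[\tv,\tu]|^3dx\lesssim\CN\CD$. So there are coefficients $\gamma_1,\gamma_2$ with
\[
\CI=\int\big(\gamma_1\tv^2\tu_x+\gamma_2m\,\tu^2\tv_x\big)dx+O(\CN\CD).
\]
Define
\[
\mathcal C=\frac13\int(\gamma_1\tv^3+\gamma_2\tu^3)\,dx=O(\CN^3).
\]
By \eqref{pert} and $|\dot X|\lesssim\CN$,
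\[
\frac{d\mathcal C}{dt}=\int\gamma_1\tv^2\tu_x\,dx-\int(\gamma_2\tu^2)_x(\Gamma-s\tu)\,dx+O(\CN\CD).
\]
By \eqref{equiv}, $\Gamma-s\tu\equiv-(T+1)(1/v-1/\bv)=m\tv+O(\tv^2)$. In view of \eqref{prod}, we may replace $\Gamma-s\tu$ by $m\tv$ at a cost $O(\CN\CD)$. Indeed, the quadratic remainder contributes at most
\[
C\int\big(|\tu_x||\tu|\tv^2+\om^2\tu^2\tv^2\big)dx\lesssim\CN^2\CD .
\]
One more integration by parts gives $d\mathcal C/dt=\CI+O(\CN\CD)$.
\end{proof}

\end{document}
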